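\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{letterques}[letterthm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\md}{mod}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
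\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sx}{\mathsf{x}}

\begin{document}

\title{Topological simplicity of the outer automorphism groups of free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that the outer automorphism group of the free group factor $L(\F_n)$, $2\le n\le\infty$, is topologically simple and has no non-trivial continuous unitary representation. For the II$_\infty$ factor $M=L(\F_n)\otimes\cB(\ell^2)$, this determines all closed normal subgroups and all unitary representations of $\Out(M)$ in terms of the module homomorphism. In particular, the conjugates of any single trace-scaling flow generate a dense subgroup of $\Out(M)$. For every tracial von Neumann algebra $Q$, we also show that the outer automorphism group of $(Q*L(\F_\infty))\otimes\cB(\ell^2)$ has a smallest non-trivial closed normal subgroup, which is topologically simple.
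\end{abstract}

\section{Introduction}

By the structure theory of Connes and Takesaki \cite{CT77}, a type III$_1$ factor is encoded by a II$_\infty$ factor $M$ and a trace-scaling flow on $M$. When $M$ is full, Chakraborty and Novac \cite[Proposition 3.2]{CN26} recently reduced the classification of these flows to a problem about the Polish group $\Out(M)$ and the homomorphism $\delta=-\log(\md):\Out(M)\to\R$. Cocycle conjugacy classes of flows correspond to conjugacy classes of continuous splittings of $\delta$. For locally compact $\Out(M)$ and surjective $\delta$, they use Lie quotients to show that there is either one class or a continuum. They also ask which pairs $(\Out(M),\delta)$ can occur.

Most of our knowledge of these groups comes from rigid factors that were built in order to have a prescribed symmetry group. This line of work began in \cite{IPP08} and continued in \cite{FV08} and \cite{Dep10}, among others. It now realises every second countable locally compact group, and more generally every centraliser group, as the outer automorphism group of a full II$_1$ factor \cite{Vae24}. A type III$_1$ version is proved in \cite{NV26}. At the opposite extreme, Connes \cite{Con75} classified the automorphisms of the hyperfinite II$_1$ factor $R$ up to outer conjugacy and deduced that $\Out(R)$ is simple.

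The oldest full factors, the free group factors, are covered by neither approach. They have many automorphisms: those of the free group, the free Bogoljubov automorphisms, and the flows of Voiculescu \cite{Voi02}. Moreover $L(\F_\infty)\otimes\cB(\ell^2)$ carries the trace-scaling flow of R\u adulescu \cite{Rad92}. No description of a general automorphism is available. Ozawa \cite{Oza24} observed that $\Aut(L(\F_\infty))$ is contractible, so that $\Out(L(\F_\infty))$ is a $K(\Z,3)$. As far as we know, the normal subgroups and the representations of this group have not been determined before. Recall that a topological group is \textit{topologically simple} if it has no proper non-trivial closed normal subgroup. Our first main result is an analogue of Connes' theorem.

\begin{letterthm}\label{Thm: simple}
Let $2\le n\le\infty$ and $M=L(\F_n)$. The only closed normal subgroups of $\Aut(M)$ are $\{\id\}$, $\Inn(M)$ and $\Aut(M)$. In particular, $\Out(M)$ is topologically simple.
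\end{letterthm}

All our proofs are written for $n=\infty$. The case of finite $n$ follows from the isomorphism $L(\F_n)\cong L(\F_\infty)$, due to OpenAI \cite{Ope26} (see also \cite{Shl26}). We use that theorem for nothing else.

The difficulty in Theorem \ref{Thm: simple} is that an automorphism need not have any regularity with respect to a free generating family. We therefore replace a closed normal subgroup $\cN$ by its weakly closed convex hull in $\cB(L^2(M))$, which is a compact semigroup. Lemma \ref{Lemma: alternative} gives an alternative. In one case, the semigroup contains maps that project the semicircular generators onto any given finite dimensional subspace. A long product of projections along a slowly rotating subspace is close to a rotation, as in the quantum Zeno effect \cite{MS77}. This puts all Bogoljubov automorphisms in $\cN$, and from there we reach all of $\Aut(M)$. In the other case, the elements of $\cN$ satisfy a uniform asymptotic commutation relation, which forces them to be inner.

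Our second main result shows that $\Out(L(\F_n))$ is very different from the groups in the realisation theorems above.

\begin{letterthm}\label{Thm: exotic}
Let $2\le n\le\infty$. Every continuous unitary representation of $\Out(L(\F_n))$ is trivial.
\end{letterthm}

Thus $\Out(L(\F_n))$ is \textit{exotic} in the terminology of \cite{HC75}. It has no non-trivial continuous homomorphism to a locally compact group, and no non-trivial continuous action on a von Neumann algebra. In particular it is not a centraliser group, so the realisation theorem of \cite{Vae24} does not exhaust the outer automorphism groups of full II$_1$ factors.

The proof starts from the theorem of Kirillov and Olshanski on representations of the infinite orthogonal group. In any non-trivial representation of $\Aut(L(\F_\infty))$, we construct a vector that depends multilinearly on free Haar unitaries $u_1,\dots,u_d$. If inner automorphisms act trivially, such a vector behaves like a product of traces of words in large random unitaries. We merge adjacent letters until a single letter is adjacent to itself, as in $\Tr(u)$. This is impossible, because $u$ and $-u$ are approximately unitarily conjugate.

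Together, the two theorems describe the pair $(\Out(M),\delta)$ for the factor that carries R\u adulescu's flow.

\begin{lettercor}\label{Cor: flows}
Let $2\le n\le\infty$ and $M=L(\F_n)\otimes\cB(\ell^2)$.
\begin{enumerate}
\item The non-trivial closed normal subgroups of $\Out(M)$ are the groups $\delta^{-1}(C)$, where $C$ is a closed subgroup of $\R$.
\item Every continuous unitary representation of $\Out(M)$ factors through $\delta$. So does every continuous homomorphism to a locally compact group.
\item The conjugates of any one trace-scaling flow generate a dense subgroup of $\Out(M)$.
\end{enumerate}
\end{lettercor}

The proof of Theorem \ref{Thm: simple} applies to every factor that freely absorbs $L(\F_\infty)$.

\begin{letterthm}\label{Thm: free products}
Let $Q$ be a tracial von Neumann algebra and $M=(Q*L(\F_\infty))\otimes\cB(\ell^2)$. Then $\Out(M)$ has a smallest non-trivial closed normal subgroup $\cG$. The group $\cG$ is topologically simple and has trivial centraliser in $\Out(M)$. It is the closed normal subgroup of $\ker\delta\cong\Out(Q*L(\F_\infty))$ generated by the automorphisms that fix $Q$ pointwise.
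\end{letterthm}

For $Q=L(\F_\infty)\otimes L^\infty[0,1]$, this is the prime factor of \cite{CN26} with a continuum of trace-scaling flows. We do not classify the flows on these factors, and we do not characterise all pairs $(\Out(M),\delta)$. Our argument also uses in an essential way that the normal subgroups are closed, which leaves the following question.

\begin{letterques}
Is $\Out(L(\F_n))$ simple as an abstract group?
\end{letterques}

\noindent\textbf{Convention:} Von Neumann algebras have separable predual. Free products are taken with respect to the given traces. Unitary representations are strongly continuous.

\section{Preliminaries}

\subsection{Full factors and trace-scaling flows}\label{Subsec: full}

Let $(M,\tau)$ be a II$_1$ factor. We view $\Aut(M)$ as a closed subgroup of the unitary group of $L^2(M)$. A sequence in $\Aut(M)$ converges to a given automorphism as soon as it does so in $\|\cdot\|_2$ on a generating set of $M$. For $P\subset M$, we write $\Aut(M/P)$ for the group of automorphisms that fix $P$ pointwise.

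The factor $M$ is \textit{full} if $\Inn(M)$ is closed. In that case, if $\Ad(w_n)\to\id$, then $\|w_n-1\|_2\to0$ after multiplying the $w_n$ by scalars \cite{Con74}. Hence $\Ad(w_n)\to\id$ uniformly on the unit ball. We also use the standard fact that two Haar unitaries in a II$_1$ factor are approximately unitarily conjugate in $\|\cdot\|_2$.

Put $M^\infty=M\otimes\cB(\ell^2)$. The module of $\Theta\in\Aut(M^\infty)$ is defined by $\Tr\circ\,\Theta=\md(\Theta)\Tr$. If $M$ is full, then $\delta=-\log(\md)$ is a continuous homomorphism on the Polish group $\Out(M^\infty)$. The map $\gamma\mapsto\gamma\otimes\id$ identifies $\Out(M)$ with $\ker\delta$. A flow $\alpha$ on $M^\infty$ is \textit{trace-scaling} if $\delta([\alpha_t])=t$ for all $t\in\R$.

\subsection{Representations of the orthogonal group}

Let $H$ be a separable infinite dimensional real Hilbert space, with complexification $H_\C$. We give its orthogonal group $\cO(H)$ the strong topology. For a closed subspace $K$, we denote the projection onto $K$ by $p_K$, and we view $\cO(K^\perp)$ inside $\cO(H)$. The following theorem is due to Kirillov \cite{Kir73} and Olshanski \cite{Ols78}; see \cite{Nee14} for an exposition.

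\begin{theorem}\label{Thm: KO}
Let $\pi$ be a unitary representation of $\cO(H)$ on $\cH$. Then $\cH=\bigoplus_{d\ge0}\cH_d$, where $\cH_d$ is a subrepresentation of $H_\C^{\otimes d}\otimes\cL_d$ and $\cO(H)$ acts trivially on $\cL_d$.
\end{theorem}

Every contraction $C$ on $H$ is a weak limit of orthogonal operators $U_n$. Then $\pi(U_n)\to C^{\otimes d}\otimes1$ weakly on $\cH_d$. Taking $C=\frac12$, $C=0$ and $C=p_K$, we obtain the following facts.
\begin{enumerate}
\item[(O1)] Bounded equivariant real linear maps $\ell:H\to\cH$ take values in $\cH_1$. Since $H_\C$ is irreducible, they form a Hilbert space $\cL$ with $\langle\ell(e),\ell'(f)\rangle=\langle e,f\rangle\langle\ell,\ell'\rangle$, and $\cH_1=H\otimes_\R\cL$.
\item[(O2)] If $U_n\to0$ weakly, then $\pi(U_n)$ converges weakly to the projection onto the invariant vectors.
\item[(O3)] If $K^\perp$ is infinite dimensional, a vector is fixed by $\cO(K^\perp)$ if and only if its component in $\cH_d$ lies in $K_\C^{\otimes d}\otimes\cL_d$ for every $d$.
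\end{enumerate}

\subsection{Free Gaussian algebras}\label{Subsec: Gaussian}

We refer to \cite{VDN92} for the facts recalled here. The free Gaussian algebra $\Gamma(K)\cong L(\F_{\dim K})$ of a real Hilbert space $K$ is generated by semicircular elements $s(e)$, $e\in K$. They depend linearly on $e$, and $\|s(e)\|_2=\|e\|$. Orthogonal direct sums correspond to free products.

If $e,f$ are orthonormal, then $c=(s(e)+is(f))/\sqrt2$ is \textit{circular}. In its polar decomposition $c=uh$, the element $u$ is a Haar unitary, $h$ has a diffuse distribution, and $u$ and $h$ are free. A diffuse abelian algebra is generated by a semicircular element and also by a Haar unitary. We pass freely between these two kinds of generators.

Suppose that $x$ is a Haar unitary or a circular element, and that $a,b\in\cU(P)$. In $P*W^*(x)$, the element $axb$ has the same $*$-distribution as $x$ and is free from $P$. So $x\mapsto axb$ defines an automorphism that fixes $P$. We describe automorphisms by listing only the free generators that they move. An automorphism of one factor of a free product is always extended by the identity on the other factors.

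Until the end of Section \ref{Sec: normal}, we fix a tracial von Neumann algebra $Q$ and an orthonormal basis $(e_n)_{n\ge1}$ of $H$. We put
\[
M=Q*\Gamma(H),\qquad M_K=Q*\Gamma(K)\ \text{ for } K\subset H,\qquad K_m=\operatorname{span}(e_1,\dots,e_m).
\]
If $\dim K\ge2$, then $M_K$ is a full II$_1$ factor. Every $U\in\cO(H)$ defines a \textit{Bogoljubov automorphism} $\beta_U\in\Aut(M/Q)$ by $\beta_U(s(e))=s(Ue)$.

Write $(x\otimes y)\#z=xzy$. Suppose that $z$ is a semicircular or circular element of $2$-norm one that is free from $M_K$. Then $\xi\mapsto\xi\#z$ extends to an isometry on $L^2(M_K)\otimes L^2(M_K)$. Put $c_n=(s(e_{2n-1})+is(e_{2n}))/\sqrt2$. Approximating elements of $M$ by bounded sequences from $\bigcup_mM_{K_m}$, we get
\begin{equation}\label{eq: asymptotic}
\lim_n\|\xi\#s(e_n)\|_2=\lim_n\|\xi\#c_n\|_2=\|\xi\|_2\quad\text{for all }\xi\in M\otimes_{\rm alg}M.
\end{equation}
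In particular $\beta_{-1}$ is outer, since $\|ws(e_n)+s(e_n)w\|_2\to\|w\otimes1+1\otimes w\|_2\ne0$ for every unitary $w$.

\begin{lemma}\label{Lemma: first chaos}
Let $K\subset H$ be finite dimensional, let $\varepsilon\ge0$, and let $T:K^\perp\to L^2(M)$ be a bounded real linear map. Suppose that $\|\beta_U(Te)-T(Ue)\|_2\le\varepsilon\|e\|$ for all $e\in K^\perp$ and $U\in\cO(K^\perp)$. Then there is $\xi\in L^2(M_K)\otimes L^2(M_K)$ such that $\|Te-\xi\#s(e)\|_2\le\varepsilon\|e\|$ for all $e\in K^\perp$.
\end{lemma}

\begin{proof}
Average $\beta_U^{-1}TU$ over an increasing sequence of finite dimensional orthogonal groups with dense union in $\cO(K^\perp)$. A weak cluster point $T_0$ of the averages is equivariant, and $\|T-T_0\|\le\varepsilon$. The Fock space model of $M=M_K*\Gamma(K^\perp)$ (see \cite{Shl99}) gives an equivariant decomposition
\[
L^2(M)=\bigoplus_{d\ge0}L^2(M_K)\otimes\big(K^\perp_\C\otimes L^2(M_K)\big)^{\otimes d},
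\]
in which $x\otimes e\otimes y$ corresponds to $xs(e)y$. By (O1), $T_0e=\xi\#s(e)$ for some $\xi$.
\end{proof}

The next lemma is the stabilisation argument of Dadarlat and Pennig \cite{DP16} in its free product form; compare \cite{Oza24} and \cite{Shl26}. Put $\widetilde M=Q*\Gamma(H\oplus H)=M*\Gamma(H)$. Choose surjective isometries $H\to H\oplus H$ such that the $n$-th one sends $e_j$ to $e_j\oplus0$ for $j\le n$. Let $\Phi_n:M\to\widetilde M$ be the induced isomorphisms, which are the identity on $Q$.

\begin{lemma}\label{Lemma: stabilisation}
If $\widetilde\gamma\in\Aut(\widetilde M)$ restricts to $\gamma\in\Aut(M)$, then $\Phi_n^{-1}\widetilde\gamma\Phi_n\to\gamma$. In particular, every $\gamma\in\Aut(M)$ is the limit of the automorphisms $\Phi_n^{-1}(\gamma*\id)\Phi_n$. Each of these is the identity on $\Gamma(L)$ for some infinite dimensional subspace $L\subset H$.
\end{lemma}

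\begin{proof}
We have $\|\Phi_n(x)-x\|_2\to0$ for all $x\in M$. Therefore
\[
\|\Phi_n^{-1}\widetilde\gamma\Phi_n(x)-\gamma(x)\|_2=\|\widetilde\gamma\Phi_n(x)-\Phi_n\gamma(x)\|_2\to0.\qedhere
\]
\end{proof}

\section{Closed normal subgroups}\label{Sec: normal}

\subsection{The convex hull of a normal subgroup}

Fix a closed subgroup $\cN<\Aut(M)$ that is normalised by $\Aut(M/Q)$. Let $\cS\subset\cB(L^2(M))$ be its convex hull, closed in the weak operator topology. Then $\cS$ is a weakly compact convex semigroup of contractions. Each element of $\cS$ restricts to a trace preserving unital completely positive map on $M$. For $K\subset H$ with $2\le\dim K<\infty$, put
\[
\cS_K=\{T\in\cS\mid T(x)=x\text{ for all }x\in M_K\}.
\]
This is again a weakly compact convex semigroup. Its elements are $M_K$-bimodular, because $M_K$ lies in their multiplicative domain.

\begin{lemma}\label{Lemma: alternative}
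For every such $K$, one of the following holds.
\begin{enumerate}
\item[(a)] There is $E_K\in\cS_K$ such that $E_K(s(e))=s(p_Ke)$ for all $e\in H$.
\item[(b)] We have $T(s(e))=s(e)$ for all $T\in\cS_K$ and all $e\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $T\in\cS_K$, let $P_T$ be the orthogonal projection onto the fixed vectors of $T$. The mean ergodic theorem gives $P_T\in\cS_K$. By strict convexity of Hilbert space, $P_{(T+T')/2}=P_T\wedge P_{T'}$. So the $P_T$ form a decreasing net. Its limit $E_K$ belongs to $\cS_K$ and is the projection onto the common fixed vectors of $\cS_K$.

The group $\Aut(M/M_K)$ normalises $\cS_K$ and hence commutes with $E_K$. Lemma \ref{Lemma: first chaos}, with $\varepsilon=0$, gives $\xi\in L^2(M_K)\otimes L^2(M_K)$ such that $E_K(s(e))=\xi\#s(e)$ for all $e\in K^\perp$.

Let $c$ be the circular element of an orthonormal pair in $K^\perp$, and let $a,b\in\cU(M_K)$. The map $E_K$ is bimodular and commutes with the automorphism $c\mapsto acb$. Hence
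\[
a(\xi\#c)b=E_K(acb)=\xi\#(acb).
\]
This says that $\xi$ is a central vector in $L^2(M_K\otimes M_K^{\rm op})$. As $M_K$ is a factor, $\xi$ is a scalar. As $E_K$ is a projection, this scalar is $0$ or $1$. The two values give (a) and (b), respectively.
\end{proof}

\begin{proposition}\label{Prop: Zeno}
If {\rm(a)} holds for every $K$, then $\cN$ contains $\Aut(M/Q)$.
\end{proposition}

\begin{proof}
Let $2\le\dim K<\infty$. Call a linear isometry $V:K\to H$ \textit{attainable} if some $T\in\cS$ fixes $Q$ pointwise and satisfies $T(s(e))=s(Ve)$ for all $e\in K$. Compositions of attainable isometries are attainable.

Take unit vectors $f\in K$ and $g\in K^\perp$. Put
\[
K(t)=(K\ominus\R f)\oplus\R(\cos(t)f+\sin(t)g),\qquad T_n=E_{K(n\theta)}\cdots E_{K(2\theta)}E_{K(\theta)},
\]
where $\theta=\pi/(2n)$. The operator $T_n\in\cS$ fixes $Q$ and $s(K\ominus\R f)$. It sends $s(f)$ to $\cos(\theta)^ns(g)$, and $\cos(\theta)^n\to1$. Taking a weak cluster point, we see that the isometry which sends $f$ to $g$ and fixes $K\ominus\R f$ is attainable.

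Every isometry $V:K\to H$ is a composition of maps of this kind. Indeed, first move the vectors of an orthonormal basis of $K$, one at a time, to an orthonormal family that is orthogonal to $K+VK$. Then move them, one at a time, to their images under $V$. So every isometry is attainable.

Let $U\in\cO(H)$, and let $F$ be a finite subset of $Q\cup s(H)$. We have just shown that some element of $\cS$ agrees with $\beta_U$ on $F$. The function $T\mapsto\operatorname{Re}\sum_{x\in F}\langle T(x),\beta_U(x)\rangle$ is affine and weakly continuous. So its supremum on $\cN$ equals its supremum on $\cS$, which is $\sum_{x\in F}\|x\|_2^2$. This means that
\[
\inf_{\gamma\in\cN}\sum_{x\in F}\|\gamma(x)-\beta_U(x)\|_2^2=0.
\]
Since $\cN$ is closed, $\beta_U\in\cN$.

Finally, let $\gamma\in\Aut(M/Q)$. Let $\sigma$ be the Bogoljubov automorphism of $\widetilde M$ that exchanges the two copies of $H$. The automorphism $\sigma(\gamma*\id)^{-1}\sigma$ is the identity on $M$. Hence
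\[
\widetilde\gamma=(\gamma*\id)\,\sigma\,(\gamma*\id)^{-1}\sigma
\]
restricts to $\gamma$ on $M$. Each $\Phi_n^{-1}\widetilde\gamma\Phi_n$ is a commutator of an element of $\Aut(M/Q)$ with a Bogoljubov automorphism, so it belongs to $\cN$. By Lemma \ref{Lemma: stabilisation}, $\gamma\in\cN$.
\end{proof}

\subsection{A criterion for innerness}

We allow non-unital homomorphisms in the next lemma, in order to treat trace-scaling automorphisms later.

\begin{lemma}\label{Lemma: inner}
Let $\theta:M\to M$ be a non-zero normal $*$-homomorphism. Suppose that
\[
\varepsilon_m=\sup\big\{\|\kappa\theta(s(e))-\theta\kappa(s(e))\|_2\;\big|\;\kappa\in\Aut(M/M_{K_m}),\ \|e\|\le1\big\}
\]
tends to $0$ as $m\to\infty$. Then $\theta$ is an inner automorphism.
\end{lemma}

\begin{proof}
Put $p=\theta(1)$ and $r=\|p\|_2$, so that $\|\theta(x)\|_2=r\|x\|_2$ for all $x\in M$. Fix $0<\varepsilon<r/10$ and choose $m$ with $\varepsilon_m\le\varepsilon$. Write $K=K_m$. By Lemma \ref{Lemma: first chaos} and density, there is $\xi\in M_K\otimes_{\rm alg}M_K$ such that
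\[
\|\theta(s(e))-\xi\#s(e)\|_2\le2\varepsilon\|e\|\quad\text{for all }e\in K^\perp.
\]
In particular $\|\xi\|_2\ge r-2\varepsilon>8\varepsilon$, and $\|\theta(c_n)-\xi\#c_n\|_2\le3\varepsilon$ for large $n$.

Let $l\ge m$ and $a\in\cU(M_{K_l})$. For large $n$, the automorphism $\kappa:c_n\mapsto ac_n$ belongs to $\Aut(M/M_K)$. Thus $\|\kappa\theta(c_n)-\theta(a)\theta(c_n)\|_2\le2\varepsilon$, and therefore
\[
\|\xi\#(ac_n)-\theta(a)(\xi\#c_n)\|_2\le8\varepsilon.
\]
Letting $n\to\infty$ and using \eqref{eq: asymptotic}, we get
\[
\|(\theta(a)\otimes1)\,\xi\,(a^*\otimes1)-\xi\|_2\le8\varepsilon.
\]
The unitaries $a$ considered here are dense in $\cU(M)$, so the inequality holds for all $a\in\cU(M)$.

The closed convex hull of the vectors $(\theta(a)\otimes1)\xi(a^*\otimes1)$ lies in $pL^2(M)\otimes L^2(M)$ and does not contain $0$. Its element $\xi_0$ of minimal norm satisfies $(\theta(a)\otimes1)\xi_0=\xi_0(a\otimes1)$ for all $a\in M$. Slicing the second tensor factor gives a non-zero $w\in pL^2(M)$ with $\theta(a)w=wa$ for all $a\in M$. Then $w^*w$ is central, so $w$ is a multiple of a unitary. Hence $p=1$ and $\theta$ is inner.
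\end{proof}

\begin{proposition}\label{Prop: inner case}
If {\rm(b)} holds for some $K$, then $\cN\subset\Inn(M)$.
\end{proposition}

\begin{proof}
We first claim that every sequence $\gamma_n\to\id$ in $\cN$ satisfies
\begin{equation}\label{eq: uniform}
\sup_{\|e\|\le1}\|\gamma_n(s(e))-s(e)\|_2\to0.
\end{equation}
As $K$ is finite dimensional, it is enough to consider a sequence of unit vectors $f_n\in K^\perp$. Fix a unit vector $f\in K^\perp$ and choose $U_n\in\cO(K^\perp)$ with $U_nf_n=f$. The automorphisms $\gamma_n'=\beta_{U_n}\gamma_n\beta_{U_n}^{-1}$ belong to $\cN$ and converge to the identity on $M_K$. So every weak cluster point of $(\gamma'_n)$ lies in $\cS_K$, and fixes $s(f)$ by (b). Therefore
\[
\langle\gamma_n(s(f_n)),s(f_n)\rangle=\langle\gamma_n'(s(f)),s(f)\rangle\to1,
\]
which proves the claim.

Now let $\alpha\in\cN$, and take any sequence $\kappa_m\in\Aut(M/M_{K_m})$. Then $\kappa_m\to\id$. So the commutators $\gamma_m=\kappa_m^{-1}\alpha^{-1}\kappa_m\alpha\in\cN$ also tend to the identity. Since
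\[
\|\gamma_m(x)-x\|_2=\|\kappa_m\alpha(x)-\alpha\kappa_m(x)\|_2,
\]
\eqref{eq: uniform} shows that $\alpha$ satisfies the hypothesis of Lemma \ref{Lemma: inner}. Hence $\alpha$ is inner.
\end{proof}

\subsection{Proofs of Theorems \ref{Thm: simple} and \ref{Thm: free products}}

Lemma \ref{Lemma: alternative} and Propositions \ref{Prop: Zeno} and \ref{Prop: inner case} together prove the following.

\begin{theorem}\label{Thm: dichotomy}
Let $M=Q*L(\F_\infty)$. A closed subgroup of $\Aut(M)$ that is normalised by $\Aut(M/Q)$ either is contained in $\Inn(M)$ or contains $\Aut(M/Q)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Thm: simple}]
Take $Q=\C$ in Theorem \ref{Thm: dichotomy}. A proper closed normal subgroup of $\Aut(M)$ is then contained in $\Inn(M)$. The latter group is simple by de la Harpe's theorem \cite{dlH79}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: free products}]
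We keep the notation $M=Q*\Gamma(H)$, so that the factor in the statement is $M^\infty$. Let $\cG$ be the closed normal subgroup of $\Out(M)$ generated by the image of $\Aut(M/Q)$. It is non-trivial because $\beta_{-1}$ is outer. By Theorem \ref{Thm: dichotomy}, it is the smallest non-trivial closed normal subgroup of $\Out(M)=\ker\delta$. In particular it is normal in $\Out(M^\infty)$.

Let $\cN\subset\Aut(M)$ be the preimage of a non-trivial closed normal subgroup of $\cG$. For every $\alpha\in\Aut(M)$, the group $\alpha^{-1}\cN\alpha$ is normalised by $\Aut(M/Q)$ and is not contained in $\Inn(M)$. So it contains $\Aut(M/Q)$. Thus $\cN$ contains every conjugate of $\Aut(M/Q)$, and its image is $\cG$. This proves that $\cG$ is topologically simple.

Next, suppose that the class of $\Theta\in\Aut(M^\infty)$ centralises $\cG$. Passing to the inverse if necessary, assume that $\md(\Theta)\le1$. Let $q\in\cB(\ell^2)$ be a minimal projection. After an inner perturbation, $\Theta(1\otimes q)=p\otimes q$ for a projection $p\in M_{K_1}$. Define the isomorphism $\theta:M\to pMp$ by $\Theta(x\otimes q)=\theta(x)\otimes q$.

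Take any sequence $\kappa_m\in\Aut(M/M_{K_m})$. The commutator of $\kappa_m\otimes\id$ and $\Theta$ is inner and fixes $p\otimes q$. Hence $\kappa_m\theta\kappa_m^{-1}\theta^{-1}$ is an inner automorphism of $pMp$. These inner automorphisms tend to the identity. By fullness, they do so uniformly on the unit ball. Therefore $\|\kappa_m\theta(x)-\theta\kappa_m(x)\|_2\to0$ uniformly on bounded subsets of $M$. Lemma \ref{Lemma: inner} shows that $p=1$ and that $\theta$ is inner. Hence $\Theta$ is inner, and $\cG$ has trivial centraliser.

Finally, a non-trivial closed normal subgroup of $\Out(M^\infty)$ cannot centralise $\cG$. It therefore intersects $\cG$ non-trivially, and so it contains $\cG$.
\end{proof}

\section{Unitary representations}\label{Sec: representations}

In this section $M=\Gamma(H)\cong L(\F_\infty)$, and $\pi$ is a unitary representation of $\Aut(M)$ on $\cH$. We do not assume that $\pi$ is trivial on $\Inn(M)$ until Section \ref{Subsec: merging}.

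\subsection{Supports and linear relations}

We say that $\xi\in\cH$ is \textit{supported on} $P\subset M$ if it is fixed by $\Aut(M/P)$. In that case $\pi(\gamma)\xi$ depends only on $\gamma|_P$, and it is supported on $\gamma(P)$.

\begin{lemma}\label{Lemma: support}
Let $M=P*\Gamma(H')$ be a free product decomposition with $H'$ infinite dimensional.
\begin{enumerate}
\item Suppose that $\xi$ is fixed by the Bogoljubov automorphisms of $\Gamma(H')$. Then $\xi$ is supported on $P$. Moreover, if $\gamma_n,\gamma\in\Aut(M)$ and $\gamma_n\to\gamma$ pointwise on $P$, then $\pi(\gamma_n)\xi\to\pi(\gamma)\xi$.
\item Let $K,K'\subset H'$ be finite dimensional. A vector that is supported on $P*\Gamma(K)$ and on $P*\Gamma(K')$ is supported on $P*\Gamma(K\cap K')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1, it suffices to show that $\pi(\gamma_n)\xi\to\xi$ whenever $\gamma_n\to\id$ pointwise on $P$. Constant sequences then give the first assertion. By Lemma \ref{Lemma: stabilisation} with $Q=P$, we may perturb $\gamma_n$ and assume that it is the identity on $\Gamma(L_n)$ for an infinite dimensional $L_n\subset H'$.

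Choose $U_n\in\cO(H')$ that maps the first $n$ vectors of a fixed orthonormal basis into $L_n$. Then $\beta_{U_n}^{-1}\gamma_n\beta_{U_n}\to\id$ in $\Aut(M)$. Since $\xi$ is fixed by $\beta_{U_n}$,
\[
\|\pi(\gamma_n)\xi-\xi\|=\|\pi(\beta_{U_n}^{-1}\gamma_n\beta_{U_n})\xi-\xi\|\to0.
\]
Statement 2 follows from (O3) and statement 1.
\end{proof}

The next lemma is the analytic part of the proof. It says that vectors of degree one obey every linear relation that holds among the semicircular elements, even when these come from different free generating families.

\begin{lemma}\label{Lemma: linear relations}
Let $\ell_0:H\to\cH$ be a bounded $\cO(H)$-equivariant real linear map. Let $\gamma_k\in\Aut(M)$, $f_k\in H$ and $t_k\in\C$ for $1\le k\le r$. If $\sum_kt_k\gamma_k(s(f_k))=0$, then $\sum_kt_k\pi(\gamma_k)\ell_0(f_k)=0$.
\end{lemma}

\begin{proof}
The elements $\gamma_k(s(f_k))$ are self-adjoint, so we may assume that the $t_k$ are real. Rescaling and composing with Bogoljubov automorphisms, we may assume that $f_k=e_1$ for all $k$. The approximations of the $\gamma_k$ in Lemma \ref{Lemma: stabilisation} satisfy the same linear relation. So we may also assume that
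\[
H=\R z\oplus H_1\oplus H_2\oplus\cdots,\qquad e_1\in H_1,\qquad\gamma_k\in\Aut(\Gamma(H_1)),
\]
where $z$ is a unit vector and the $H_j$ are copies of $H_1$. Let $e^{(j)}\in H_j$ and $\gamma_k^{(j)}\in\Aut(\Gamma(H_j))$ be the copies of $e_1$ and $\gamma_k$. For $m\ge1$, put
\[
\bar e=m^{-1/2}\sum_{j\le m}e^{(j)},\qquad\bar\gamma_k=\gamma_k^{(1)}\cdots\gamma_k^{(m)}.
\]

Let $\cL$ be as in (O1). By Lemma \ref{Lemma: support}, $\ell(f)$ is supported on $\Gamma(\R f)$ for all $\ell\in\cL$ and $f\in H$. Define isometries $V_0,V_1,\dots,V_r:\cL\to\cH$ by
\[
V_0\ell=\ell(z),\qquad V_k\ell=\pi(\bar\gamma_k)\ell(\bar e)=m^{-1/2}\sum_{j\le m}\pi(\gamma_k^{(j)})\ell(e^{(j)}).
\]
For $j\ne j'$, applying the inverse of $\pi(\gamma_k^{(j)}\gamma_l^{(j')})$ shows that $\pi(\gamma_k^{(j)})\ell(e^{(j)})$ is orthogonal to $\pi(\gamma_l^{(j')})\ell'(e^{(j')})$. It follows that the operators $V_k^*V_l$ do not depend on $m$. In the same way, $V_0^*V_k=0$ for $k\ge1$. Put $X_k=V_kV_0^*-V_0V_k^*$, so that
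\begin{equation}\label{eq: exponential}
e^{tX_k}=1+\sin(t)X_k+(\cos(t)-1)(V_0V_0^*+V_kV_k^*).
\end{equation}
Let $R_t\in\cO(H)$ be the rotation of the plane spanned by $z$ and $\bar e$ with $R_tz=\cos(t)z+\sin(t)\bar e$. Put $g_k(t)=\bar\gamma_k\beta_{R_t}\bar\gamma_k^{-1}$.

\smallskip
\noindent\textbf{Claim.} For all $k\ge1$, $l\ge0$, $t\in\R$ and $\ell\in\cL$, we have
\[
\|(\pi(g_k(t))-e^{tX_k})V_l\ell\|\to0\quad\text{as }m\to\infty.
\]

Conjugating by $\pi(\bar\gamma_k)$ replaces each $\gamma_l$ by $\gamma_k^{-1}\gamma_l$ and does not change $V_0$. So we may assume that $\gamma_k=\id$. Then $e^{tX_k}$ equals $\pi(\beta_{R_t})$ on $\cH_0\oplus\cH_1$, and it equals the identity on $\cH_d$ for $d\ge2$. This settles the case $l=0$.

For $l\ge1$, let $\zeta_d^{(j)}$ be the component of $\pi(\gamma_l^{(j)})\ell(e^{(j)})$ in $\cH_d$. Its norm does not depend on $j$. By (O3), it lies in $(H_j)_\C^{\otimes d}\otimes\cL_d$. Fix $d\ge2$, and let $q$ be the projection onto the span of $z$ and $\bar e$, acting in one of the $d$ tensor legs. Then $\|q\zeta_d^{(j)}\|\le m^{-1/2}\|\zeta^{(1)}_d\|$. The vectors $q\zeta_d^{(j)}$ are pairwise orthogonal, because another leg lies in $H_j$. Hence $\bar\zeta_d=m^{-1/2}\sum_j\zeta_d^{(j)}$ satisfies $\|q\bar\zeta_d\|\le m^{-1/2}\|\zeta_d^{(1)}\|$. Applying $R_t$ one leg at a time gives
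\[
\|(\pi(\beta_{R_t})-1)\bar\zeta_d\|\le2\min(1,dm^{-1/2})\,\|\zeta_d^{(1)}\|.
\]
The claim follows by summing the squares over $d\ge2$ and using dominated convergence.

\smallskip
By \eqref{eq: exponential}, the operator $e^{tX_k}$ sends a vector $\sum_lV_l\ell_l$ to a vector $\sum_lV_l\ell_l'$, where the $\ell'_l$ do not depend on $m$. So the claim can be iterated. For any fixed word we get
\[
\lim_{m\to\infty}\big\langle\pi\big(g_{k_1}(\theta_1)\cdots g_{k_p}(\theta_p)\big)\ell_0(z),\ell_0(z)\big\rangle=\big\langle e^{\theta_1X_{k_1}}\cdots e^{\theta_pX_{k_p}}V_0\ell_0,V_0\ell_0\big\rangle.
\]
The right-hand side does not depend on $m$, and from now on we compute it with $m=1$.

Fix $t\in\R$, put $X=\sum_kt_kX_k$, and consider the words
\[
\alpha_n=\big(g_1(tt_1/n)\cdots g_r(tt_r/n)\big)^n,
\]
formed with $m=m(n)$. If $m(n)$ grows fast enough, the Lie product formula for bounded operators gives
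\begin{equation}\label{eq: Trotter}
\langle\pi(\alpha_n)\ell_0(z),\ell_0(z)\rangle\to\langle e^{tX}V_0\ell_0,V_0\ell_0\rangle.
\end{equation}
We choose $m(n)$ so that \eqref{eq: Trotter} also holds for the representation on $L^2(M)$, with the map $s$ in place of $\ell_0$. In that representation $XV_0s=\sum_kt_k\gamma_k(s(e_1))=0$. Thus $\alpha_n(s(z))\to s(z)$.

By Lemma \ref{Lemma: support}, it follows that $\pi(\alpha_n)\ell_0(z)\to\ell_0(z)$. Now \eqref{eq: Trotter} shows that $e^{tX}V_0\ell_0=V_0\ell_0$ for all $t$. Hence
\[
0=XV_0\ell_0=\sum_kt_k\pi(\gamma_k)\ell_0(e_1).\qedhere
\]
\end{proof}

\subsection{Multilinear vectors}

Consider a decomposition $M=P*N$, where $P$ is generated by free Haar unitaries $u_1,\dots,u_d$ and $N=\Gamma(H')$ with $H'$ infinite dimensional. For $a\in\cU(N)$, define elements of $\Aut(M/N)$ by
\[
L_i(a):u_i\mapsto au_i,\qquad R_i(a):u_i\mapsto u_ia.
\]
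We have $L_i(b)L_i(a)=L_i(ab)$ and $R_i(a)R_i(b)=R_i(ab)$. The $2d$ groups $L_i(\cU(N))$ and $R_i(\cU(N))$ commute with each other.

\begin{definition}
A vector $\eta\in\cH$ is \textit{multilinear of length $d\ge1$} if, for some such decomposition, $\eta$ is supported on $P$ and all the maps $a\mapsto\pi(L_i(a))\eta$ and $a\mapsto\pi(R_i(a))\eta$ extend to complex linear maps on $N$.
\end{definition}

\begin{remark}\label{Rem: smaller algebra}
If $\eta$ is supported on $P$, it is enough to check linearity on $\Gamma(H'')$ for one infinite dimensional closed subspace $H''\subset H'$. Indeed, an isometry of $H'$ onto $H''$ is a strong limit of operators $U_n\in\cO(H')$. So $\beta_{U_n}$ converges pointwise on $N$ to an isomorphism $\Psi:N\to\Gamma(H'')$. If $\sum_kt_ka_k=0$ with $a_k\in\cU(N)$, then
\[
\Big\|\sum_kt_k\pi(L_i(a_k))\eta\Big\|=\Big\|\sum_kt_k\pi(L_i(\beta_{U_n}(a_k)))\eta\Big\|\to\Big\|\sum_kt_k\pi(L_i(\Psi(a_k)))\eta\Big\|=0.
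\]
The same argument applies to $R_i$.
\end{remark}

\begin{proposition}\label{Prop: existence}
If $\pi$ is non-trivial, then $\cH$ contains a non-zero multilinear vector.
\end{proposition}

\begin{proof}
By Lemma \ref{Lemma: support} with $P=\C$, the group $\cO(H)$ acts non-trivially. Theorem \ref{Thm: KO} then gives $d\ge1$ and a non-zero bounded equivariant operator $\Xi:H_\C^{\otimes d}\to\cH$. Put
\[
y_i=(e_{2i-1}+ie_{2i})/\sqrt2,\qquad\xi=\Xi(y_1\otimes\dots\otimes y_d).
\]
We check that $\xi\ne0$. The span of the $\cO(H)$-orbit of $y_1\otimes\dots\otimes y_d$ contains $f_1\otimes\dots\otimes f_d$ for all pairwise orthogonal $f_i\in H$. Any $d$-tuple in $H$ is a weak limit of a bounded sequence of pairwise orthogonal $d$-tuples. So this span is dense, and $\xi\neq0$.

Let $c_i=u_ih_i$ be the polar decomposition of the circular element associated with $y_i$. Put $N=W^*(s(e_j)\mid j>2d)$ and $M_i=W^*(c_i)*N$. Apply Lemma \ref{Lemma: linear relations} to the restriction of $\pi$ to $\Aut(M_i)$, and to the map obtained by varying the $i$-th argument of $\Xi$. For $\sx$ in the group algebra $\C[\Aut(M_i)]$, we get
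\begin{equation}\label{eq: relations for c}
\sx(c_i)=0\quad\Longrightarrow\quad\pi(\sx)\xi=0.
\end{equation}

We now construct $\sa_i,\sfb_i\in\C[\Aut(W^*(c_i))]$ with $\sa_i(c_i)=u_i$ and $\sfb_i(u_i)=c_i$. For $b\in\cU(W^*(h_i))$, the automorphism $u_i\mapsto u_ib$ sends $c_i$ to $c_ib$. Taking linear combinations, we find for every $x\in W^*(h_i)$ an element of the group algebra that sends $u_i$ to $u_ix$ and $c_i$ to $c_ix$. The choice $x=h_i$ gives $\sfb_i$.

Next, let $q$ be a spectral projection of $h_i$ of trace $1/2$ on which $h_i$ is bounded below. The choice $x=qh_i^{-1}$ sends $c_i$ to $u_iq$. Let $\vartheta$ be a trace preserving automorphism of $W^*(h_i)$ with $\vartheta(q)=1-q$. Composing with $\id+\vartheta$ gives $\sa_i$.

Put $\eta=\pi(\sa_1\cdots\sa_d)\xi$. For $j\ne i$, the elements $\sa_j$ and $\sfb_j$ commute with $\Aut(M_i)$. By \eqref{eq: relations for c}, $\pi(\sfb_i\sa_i)\xi=\xi$ for each $i$. Hence $\pi(\sfb_1\cdots\sfb_d)\eta=\xi$, and $\eta\ne0$. Applying \eqref{eq: relations for c} to $\sx\sa_i$, we also get
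\begin{equation}\label{eq: relations for u}
\sx(u_i)=0\quad\Longrightarrow\quad\pi(\sx)\eta=0\qquad\text{for }\sx\in\C[\Aut(M_i)].
\end{equation}

In particular $\eta$ is fixed by $\Aut(W^*(h_i)*N)$. Put $P=W^*(u_1,\dots,u_d)$. By Lemma \ref{Lemma: support}(1), $\eta$ is supported on $P*W^*(h_j\mid j\ne i)$ for every $i$. By Lemma \ref{Lemma: support}(2), it is supported on $P$.

Again by \eqref{eq: relations for u}, the maps $a\mapsto\pi(L_i(a))\eta$ and $a\mapsto\pi(R_i(a))\eta$ extend linearly from $\cU(N)$ to $N$. By Remark \ref{Rem: smaller algebra}, $\eta$ is multilinear for the decomposition $M=P*(W^*(h_1,\dots,h_d)*N)$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: exotic}}\label{Subsec: merging}

\begin{proposition}\label{Prop: merging}
Suppose that $\pi$ is trivial on $\Inn(M)$, and let $\eta$ be a non-zero multilinear vector of length $d$. Then $d\ge2$, and there is a non-zero multilinear vector of length $d-1$.
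\end{proposition}

\begin{proof}
Let $M=P*N$ be a decomposition for $\eta$. Choose an orthonormal basis of $H'$ indexed by $\Z$. Applying one fixed Borel function to the corresponding semicircular elements, we get free Haar unitaries $(v_n)_{n\in\Z}$ that generate $N$.

Let $\cK$ be the space of vectors $\chi\in\cH$ for which all the maps $a\mapsto\pi(L_i(a))\chi$ and $a\mapsto\pi(R_i(a))\chi$ extend linearly to $N$. It is a closed subspace, and it is invariant under all $\pi(L_i(a))$ and $\pi(R_i(a))$. The linear extensions are unital $*$-antihomomorphisms $\lambda_i:N\to\cB(\cK)$ and unital $*$-homomorphisms $\rho_i:N\to\cB(\cK)$. Their $2d$ ranges commute with each other.

\smallskip
\noindent\textbf{Step 1.} \textit{There are $i,j$ such that $\langle\lambda_i(v_0)\eta,\rho_j(v_0)\eta\rangle\ne0$.}

For $a\in\cU(N)$, the inner automorphism $\Ad(a)$ of $M$ agrees on $P$ with $\prod_iL_i(a)R_i(a^*)$. Hence $\prod_i\lambda_i(a)\rho_i(a^*)\eta=\eta$. Differentiating along one-parameter groups of unitaries gives
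\[
\Lambda(x):=\sum_i\lambda_i(x)\eta=\sum_j\rho_j(x)\eta\quad\text{for all }x\in N.
\]
So it suffices to show that $\Lambda(v_0)\ne0$.

For $\gamma\in\Aut(N)$, we have $\pi(\gamma)\eta=\eta$ and $\pi(\gamma)\lambda_i(x)\eta=\lambda_i(\gamma(x))\eta$. The positive functional $x\mapsto\langle\lambda_i(x)\eta,\eta\rangle$ is therefore tracial, and so it equals $\|\eta\|^2\tau$. Thus $\Lambda$ is continuous for $\|\cdot\|_2$, and its kernel is $\Aut(N)$-invariant.

Suppose that $\Lambda(v_0)=0$. For $k\ne0$, the Haar unitary $v_0^k$ is approximately unitarily conjugate to $v_0$ in $N$. Hence $\Lambda$ vanishes on all elements of $W^*(v_0)$ of trace zero. For a projection $q\in W^*(v_0)$ of trace $1/(2d)$, this gives
\[
\sum_i\lambda_i(q)\eta=\tau(q)\Lambda(1)=\tfrac12\eta.
\]
This is impossible, since a sum of commuting projections has integer spectrum.

\smallskip
Fix such $i$ and $j$. Put $\sigma(a)=L_i(a)R_j(a^*)$, so that $\sigma(b)\sigma(a)=\sigma(ab)$.

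\smallskip
\noindent\textbf{Step 2.} \textit{There is a non-zero $\eta'\in\cK$ that is supported on $P$ and is fixed by $\sigma(a)$ for all $a\in\cU(N)$.}

Put $\eta_n=\pi(\sigma(v_n))\eta\in\cK$. The shift $v_n\mapsto v_{n+1}$ is a Bogoljubov automorphism $\beta_U$ of $N$, with $U^n\to0$ weakly, and $\eta_n=\pi(\beta_U)^n\eta_0$. By (O2), $\eta_n$ converges weakly to the projection $\eta'$ of $\eta_0$ onto the $\cO(H')$-invariant vectors. So $\eta'\in\cK$, and $\eta'$ is supported on $P$ by Lemma \ref{Lemma: support}. It is non-zero, because $\langle\eta',\eta\rangle=\langle\eta_0,\eta\rangle\ne0$ by Step 1.

Let $b$ be a unitary in $W^*(v_{-m},\dots,v_m)$. For $n>m$, let $\kappa_n$ be the automorphism $v_n\mapsto v_nb$. Then
\[
\pi(\sigma(b))\eta_n=\pi(\sigma(v_nb))\eta=\pi(\kappa_n)\eta_n.
\]
Since $\kappa_n\to\id$, taking weak limits gives $\pi(\sigma(b))\eta'=\eta'$. Such unitaries $b$ are dense in $\cU(N)$, which proves Step 2.

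\smallskip
\noindent\textbf{Step 3.} \textit{We have $i\ne j$.}

Suppose that $i=j$. Then $\sigma(a)$ is the automorphism $u_i\mapsto au_ia^*$. Choose unitaries $w_n$ in the II$_1$ factor $W^*(u_i,v_0)$ such that $w_nu_iw_n^*\to-u_i$. Let $\kappa_n\in\Aut(M/P)$ be the automorphism $v_1\mapsto v_1w_n$.

The automorphisms $\kappa_n\sigma(v_1)$ fix $\eta'$. They send $u_i$ to $v_1w_nu_iw_n^*v_1^*$ and fix the other $u_l$. So they converge pointwise on $P$ to $\sigma(v_1)L_i(-1)$. By Lemma \ref{Lemma: support},
\[
\eta'=\pi(\sigma(v_1))\lambda_i(-1)\eta'=-\eta',
\]
which is a contradiction.

\smallskip
\noindent\textbf{Step 4.} \textit{The vector $\eta'$ is multilinear of length $d-1$.}

By Step 3, $d\ge2$. Put $w=u_ju_i$. The unitaries $w$ and $u_l$, for $l\ne i,j$, are $d-1$ free Haar unitaries. They generate an algebra $P'$ with $P=P'*W^*(u_j)$.

The automorphism $\sigma(v_0)$ fixes $P'$ pointwise and sends $u_j$ to $u_jv_0^*$. Let $\kappa\in\Aut(M/P)$ be the automorphism $v_0\mapsto v_0^*u_j$. Then $\kappa\sigma(v_0)$ fixes $\eta'$, fixes $P'$ pointwise, and sends $u_j$ to $v_0$. So $\eta'$ is supported on $P'*W^*(v_0)$ as well as on $P'*W^*(u_j)$. By Lemma \ref{Lemma: support}(2), it is supported on $P'$.

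For $a\in\cU(N)$, the automorphisms $L_j(a)$ and $R_i(a)$ send $w$ to $aw$ and $wa$, respectively, and they fix the other generators of $P'$. For $l\ne i,j$, the automorphisms $L_l(a)$ and $R_l(a)$ fix $w$. Since $\eta'\in\cK$, the linearity conditions for the generators of $P'$ therefore hold on $N$. By Remark \ref{Rem: smaller algebra}, $\eta'$ is multilinear for the decomposition $M=P'*(W^*(u_j)*N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: exotic}]
Let $\pi$ be a unitary representation of $\Aut(M)$ that is trivial on $\Inn(M)$. By Proposition \ref{Prop: merging}, there is no non-zero multilinear vector of minimal length, and hence none at all. By Proposition \ref{Prop: existence}, $\pi$ is trivial.
\end{proof}

\subsection{Applications to trace-scaling flows}

\begin{proof}[Proof of Corollary \ref{Cor: flows}]
Here $M=L(\F_\infty)\otimes\cB(\ell^2)$. By \cite{Rad92}, the homomorphism $\delta$ is surjective. It therefore induces a topological isomorphism $\Out(M)/\ker\delta\cong\R$. Theorem \ref{Thm: free products} with $Q=\C$ shows that every non-trivial closed normal subgroup contains $\ker\delta$. This proves 1.

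By Theorem \ref{Thm: exotic}, every unitary representation of $\Out(M)$ is trivial on $\ker\delta\cong\Out(L(\F_\infty))$. A locally compact group acts faithfully in its regular representation. This proves 2.

The closed normal subgroup generated by a trace-scaling flow is mapped onto $\R$ by $\delta$. By 1, it is all of $\Out(M)$. This proves 3.
\end{proof}

\end{document}
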